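# Heights grow like degrees for plane polynomial maps, outside one exceptional family

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $f$ be a dominant polynomial map of the plane over $\overline{\mathbf Q}$, with dynamical degree $\lambda_1>1$ and topological degree $\lambda_2$. We prove that $h(f^n(P))\asymp\deg f^n$ along every Zariski dense orbit, unless $f$ belongs to an explicit exceptional family. This gives the Kawaguchi–Silverman conjecture and Silverman's canonical height conjecture for all non-exceptional maps, including those in the range $\lambda_1\le\lambda_2<\lambda_1^2$. For an exceptional map, a counterexample would have bounded denominators and would contradict Vojta's conjecture. We also prove the conjecture of Jonsson and Wulcan on points of canonical height zero, with no exceptions.

## 1. Introduction

Let $k=\overline{\mathbf Q}$, and let $f:\mathbf A^2\to\mathbf A^2$ be a dominant polynomial map over $k$ with $\lambda_1=\lim(\deg f^n)^{1/n}>1$. Its topological degree satisfies $\lambda_2\le\lambda_1^2$. By [FJ1], $\deg f^n\asymp n^\ell\lambda_1^n$ with $\ell\in\{0,1\}$, and $\ell=0$ if $\lambda_2<\lambda_1^2$. With $h$ the logarithmic Weil height, put
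$$\alpha_f(P)=\limsup\max\{1,h(f^nP)\}^{1/n},\qquad \hat h(P)=\limsup\frac{h(f^nP)}{n^\ell\lambda_1^n}.$$
We consider three conjectures.

* **(KS)** (Kawaguchi–Silverman [Si2, KS].) If the orbit of $P$ is Zariski dense, then $\alpha_f(P)=\lambda_1$.
* **(S)** (Silverman [Si2, Conjecture 3].) If the orbit of $P$ is Zariski dense, then $\hat h(P)>0$.
* **(JW)** (Jonsson–Wulcan [JW].) The function $\hat h$ is finite. If $\lambda_2<\lambda_1^2$, then $\hat h(P)=0$ implies $\alpha_f(P)<\lambda_1$.

**Previous results.** Jonsson and Wulcan proved (JW) for $\lambda_2<\lambda_1$. For surface maps, (KS) is known when $\lambda_2<\lambda_1$ or $\lambda_2=\lambda_1^2$, by Matsuzawa–Wang [MW] and Xie [X2]. Together these results give (S) for $\lambda_2<\lambda_1$. (KS) is also known for morphisms of projective surfaces [MSS, MZ].

In the range $\lambda_1\le\lambda_2<\lambda_1^2$, all three conjectures were open. There, Matsuzawa [Ma], combined with [X1], gives $\alpha_f(P)\in\{\lambda_1,\lambda_2/\lambda_1\}$ for dense orbits, and Hu–Song [HS] give $\hat h<\infty$.

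**New results.** Let $V$ be the space of valuations $v:k[x,y]\to\mathbf R\cup\{+\infty\}$ that are trivial on $k^*$ and satisfy $\min\{v(x),v(y)\}=-1$. Put
$$d(f^n,v)=\max\{0,-v(x\circ f^n),-v(y\circ f^n)\}.$$
Call $v$ *slow* if $d(f^n,v)=o(\lambda_1^n)$. Call $f$ *exceptional* if both of the following hold.

* **(E1)** $\lambda_1$ is an integer, $\lambda_1<\lambda_2<\lambda_1^2$, and $\gcd(\lambda_1,\lambda_2)=1$.
* **(E2)** There are only finitely many slow valuations, and each is infinitely singular, meaning that its value group is a non-discrete subgroup of $\mathbf Q$.

**Theorem A.** *Let $P\in\mathbf A^2(k)$ have Zariski dense orbit. If $f$ is not exceptional, then*
$$h(f^nP)\asymp\deg f^n\qquad(n\to\infty).\tag{1.1}$$
*In particular, (KS) and (S) hold for $f$. If $f$ is exceptional and (1.1) fails, then:*

1. *$h(f^{n+1}P)/h(f^nP)\to\lambda_2/\lambda_1$;*
2. *the orbit is bounded at every finite place;*
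3. *the orbit contradicts Vojta's conjecture for integral points on some blowup of $\mathbf P^2$.*

**Theorem B.** *(JW) holds for every $f$.*

Thus (KS) and (S) hold whenever $\lambda_2=\lambda_1$, whenever $\lambda_1$ is irrational, for all skew products, and for all non-proper maps (which have a slow divisorial valuation [FJ2, §2.1]). Vojta's conjecture implies them for every plane polynomial map.

**What remains open.** I do not settle the exceptional case unconditionally, and exceptional maps exist. Take $f=(y,y^2-x^3)$, which has $\lambda_1=2$ and $\lambda_2=3$, and put $x_n=x\circ f^n$. If $2v(x_{n+1})\ne3v(x_n)$ for some $n$, the values $v(x_n)$ eventually double at each step. So a slow $v$ has $v(x_n)=-(3/2)^n$ for all $n$. This determines $v$, because the products $x^a\prod_{n\ge1}x_n^{e_n}$ with $e_n\in\{0,1\}$ form a basis of $k[x,y]$ and have distinct values. Hence $f$ is exceptional.

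**Method.** We pass to limits of heights and absolute values along the orbit. If the heights grow too slowly, the invariant class of [BFJ] is a finite sum of valuations, and we classify the possibilities in §4. This finiteness condition also appears in Xie's work [X1], where the divisorial case is treated for maps with non-constant Jacobian.

If the heights grow at the expected exponential rate, we obtain the exact order from the quantitative Subspace Theorem (§5). That step borrows the idea of taking preimages from [Si1] and the choice of linear forms from [CZ].

## 2. Background

Write $\lambda=\lambda_1$, $\mu=\lambda_2/\lambda_1$ and $F=k(x,y)$. The results below are stated over $\mathbf C$ in the sources. As in [JW, X1], we use them over $k$.

### Divisor classes [BFJ]

A *model* is a smooth projective surface with a birational morphism to $\mathbf P^2$. It is *admissible* if this morphism is an isomorphism over $\mathbf A^2$. The boundary $\Delta_X$ of an admissible model is a normal crossing tree of rational curves. We identify a divisor with its pullbacks to higher models.

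A divisor is *at infinity* if it is supported on some $\Delta_X$. Examples are the line at infinity $H$, and the polar divisor $D_Q$ of a polynomial $Q$, taken on a model where $Q$ is a morphism to $\mathbf P^1$. Linearly equivalent divisors at infinity are equal, and $f^*$ preserves divisors at infinity.

Divisor classes span a dense subspace of a Hilbert space $L^2$, which carries a continuous intersection form.

**(C1)** A linear form on divisor classes that is nonnegative on effective classes is called *nef*. It is represented by a class $Z\in L^2$ with $\|Z\|\lesssim Z\cdot H$. Nonzero nef classes satisfy $Z\cdot Z'\ge0$, with equality only if they are proportional. Any three nef classes satisfy $(N^2)(Z\cdot Z')\le2(N\cdot Z)(N\cdot Z')$.

**(C2)** The operators $f^*$ and $f_*$ are bounded and adjoint, and $f_*f^*=\lambda_2$.

**(C3)** If $\mu<\lambda$, there are nef classes $\theta,\theta_*$ with $\theta^2=0$ and $\theta\cdot\theta_*=H\cdot\theta_*=1$, such that $\lambda^{-n}f^{n*}Z\to(Z\cdot\theta_*)\theta$ for all $Z\in L^2$. They satisfy $f^*\theta=\lambda\theta$, $f_*\theta=\mu\theta$ and $f_*\theta_*=\lambda\theta_*$.

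### Valuations [FJ1, FJ2]

For a valuation $w$ and a divisor $D$, let $w(D)$ be the value of $w$ on a local equation of $D$ at the center of $w$. We say that $w$ is *at infinity* if $w(H)>0$. Put $f_*w=w\circ f^*$. For $v\in V$ we have $d(f^n,v)=v(f^{n*}H)$, and we put $f_\bullet v=f_*v/d(f,v)$ when $d(f,v)>0$.

**(V1)** With pointwise order and pointwise convergence, $V$ is a compact tree rooted at $-\deg$. Retractions onto segments are continuous. The ends are the curve valuations and the infinitely singular valuations. The other points are divisorial or irrational. Divisorial points are dense in $V$ and in each segment, and they include all branch points. If $u$ is infinitely singular and $Q\neq0$ is a polynomial, then $v(Q)=u(Q)$ for $v<u$ close to $u$.

**(V2)** The skewness $\alpha\le1$ is strictly decreasing, and the thinness $A$ is strictly increasing. Both are continuous on segments, rational at divisorial points and irrational at irrational points.

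**(V3)** If $\alpha(v)>-\infty$, there is a class $Z_v$ in the closed span of the divisors at infinity, such that $Z_v\cdot D=v(D)$ for all $D$ at infinity. We have $Z_u\cdot Z_v=\alpha(u\wedge v)$. If $v$ comes from a component of $\Delta_X$, then $Z_v$ is a $\mathbf Q$-divisor on $X$, and $u(Z_v)=\alpha(u\wedge v)$ for all $u\in V$.

**(V4)** Put $K_X=\operatorname{div}(dx\wedge dy)$. As $X$ is blown up, $v(K_X+\Delta_X)$ increases to $A(v)$. Equality holds if $v$ comes from a component of $\Delta_X$. Extend $A$ homogeneously, and let $J$ be the Jacobian of $f$. Then $A(f_*v)=A(v)+v(J)$ whenever $d(f,v)>0$.

**(V5)** The number $\lambda$ is an algebraic integer of degree at most two. If $\mu<\lambda$, then $\theta_*=Z_{v_*}$ for a valuation $v_*\in V$ with $f_*v_*=\lambda v_*$. Either $\lambda\notin\mathbf Q$ and $v_*$ is irrational, or $\lambda\in\mathbf Z$ and $v_*$ is divisorial or infinitely singular.

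## 3. Limits along an orbit

Let $f$ and $P$ be defined over a number field $K$. Normalize the absolute values of $K$ so that $h=\sum_{\mathfrak p}\tau_{\mathfrak p}$ on $\mathbf A^2(K)$, where $\tau_{\mathfrak p}=\log\max\{1,|x|_{\mathfrak p},|y|_{\mathfrak p}\}$. Extend each absolute value to $k$. Let $S$ be a finite set of places, containing the archimedean ones, outside which $f$ and $P$ are integral.

**Lemma 1.** *We have $h(f^nQ)\le C\deg(f^n)(h(Q)+1)$ for all $Q\in\mathbf A^2(K)$ and all $n$.*

*Proof.* Fix a place, and let $M_n$ be the supremum of $\tau\circ f^n$ on the unit bidisc over $\mathbf C_{\mathfrak p}$. The maximum principle gives $\tau\circ f^n\le M_n+\deg(f^n)\tau$. Hence $M_{n+1}\le M_n+\deg(f^n)M_1$, and so $M_n\lesssim M_1\deg f^n$. Now sum over the places, noting that $M_1=0$ outside $S$. ∎

From now until the end of §6, the orbit $P_n=f^n(P)$ is Zariski dense. Write $h_n=h(P_n)$.

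By Xie's dynamical Mordell–Lang theorem [X1], the set of $n$ for which $P_n$ lies on a given curve is a finite union of points and arithmetic progressions. Since the orbit is dense, *every curve contains only finitely many $P_n$*. By Northcott's theorem, $h(\varphi(P_n))\to\infty$ for every non-constant $\varphi\in F$.

For a fixed divisor $D$ and a fixed $\varphi\in F^*$, both $h_D(P_n)$ and $\log|\varphi(P_n)|_{\mathfrak p}$ are defined and $O(h_n)$ for large $n$. There are only countably many $D$ and $\varphi$. So every infinite set of indices has a subsequence along which all the limits
$$Z\cdot D=\lim\frac{h_D(P_n)}{h_n},\qquad w_{\mathfrak p}(\varphi)=-\lim\frac{\log|\varphi(P_n)|_{\mathfrak p}}{h_n}\quad(\mathfrak p\in S)$$
exist. The *limit class* $Z$ is nef with $Z\cdot H=1$. Each $w_{\mathfrak p}$ is a real valuation on $F$, trivial on $k^*$.

For $D$ defined over $K$, we have
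$$Z\cdot D=\sum_{\mathfrak p\in S}w_{\mathfrak p}(D)\ \ (D\text{ at infinity}),\qquad Z\cdot D\ge\sum_{\mathfrak p\in S}w_{\mathfrak p}(D)\ \ (D\text{ effective}).\tag{3.1}$$
Indeed, the local height of $P_n$ with respect to $D$ at $\mathfrak p\in S$, divided by $h_n$, tends to $w_{\mathfrak p}(D)$. The total contribution of the places outside $S$ is bounded if $D$ is at infinity, and bounded below if $D$ is effective.

**Lemma 2.** *Let $u_1,\dots,u_r$ be pairwise non-proportional valuations at infinity on $K(x,y)$. There is an effective divisor $D$ at infinity, defined over $K$, with $u_1(D)>0$ and $u_j(D)=0$ for $j>1$.*

*Proof.* The numbers $u(D_Q)=\max\{0,-u(Q)\}$ determine a valuation $u$ at infinity, as one sees by multiplying $Q$ by a large power of a coordinate of negative value. So for each $j>1$ there is a divisor $D_j$ at infinity with $u_1(D_j)>0>u_j(D_j)$. Viewed as functions of valuations, divisors at infinity are closed under $\min$ and $\max$, by principalization of ideals. Take $D=\max\{0,\min\{H,D_2,\dots,D_r\}\}$. ∎

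The next statement refines the dichotomy of [Ma].

**Proposition 3.** *Suppose $\mu<\lambda$. Then one of the following holds.*

* *The orbit is **fast**: its only limit class is $\theta_*$.*
* *The orbit is **slow**: its only limit class is $\theta/(\theta\cdot H)$, and $h_{n+1}/h_n\to\mu\ge1$.*

*Proof.* Let $\Omega$ be the set of limit classes. If $Z$ is the limit along a sequence of indices $n$, then $h_{n+j}/h_n\to Z\cdot f^{j*}H>0$. The limit along $n+j$ is
$$Z^{(j)}=f_*^jZ/(Z\cdot f^{j*}H).$$
For each $j$, every element of $\Omega$ has this form for some $Z\in\Omega$.

If $Z\cdot\theta=0$ for all $Z\in\Omega$, then (C1) and (C3) give the slow case, with $\mu\ge1$ because $h_n\to\infty$. Assume instead that $Z_0\cdot\theta>0$ for some $Z_0\in\Omega$.

By (C3), we can fix $j$ such that $|\lambda^{-j}Z\cdot f^{j*}H-Z\cdot\theta|\le1/10$ on $\Omega$. Put $q_n=\lambda^{-j}h_{n+j}/h_n$. Suppose $q_n\to q\ge1/2$ along a sequence with limit class $Z$. Then $Z^{(j)}\cdot\theta=(Z\cdot\theta)/q\ge4/5$, so $\lim q_{n+j}\ge7/10$. Hence, for large $n$, $q_n\ge1/2$ implies $q_{n+j}\ge1/2$.

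Since $Z_0^{(i)}\cdot\theta\to1$ as $i\to\infty$, there are arbitrarily late runs of $j$ consecutive indices with $q_n\ge1/2$. So $q_n\ge1/2$ for all large $n$, and $Z\cdot\theta\ge2/5$ on $\Omega$. By (C3), for each $D$ we get $Z^{(i)}\cdot D\to\theta_*\cdot D$ uniformly in $Z\in\Omega$. Therefore $\Omega=\{\theta_*\}$. ∎

## 4. Slow orbits

**Proposition 4.** *If the orbit is slow, then $f$ is exceptional, the orbit is bounded at every finite place, and $\theta\cdot(K_X+\Delta_X)>0$ for some admissible $X$.*

We may enlarge $K$. We may also replace $f$ by an iterate, since by (V5) this does not change whether $\lambda$ is an integer.

### 4.1. Totally invariant valuations

Choose a limit as in §3. Restrict the $w_{\mathfrak p}$ to $K(x,y)$, discard those not at infinity, add proportional ones together, and rescale. We obtain pairwise non-proportional valuations $w_1,\dots,w_r$ at infinity such that, for $D$ defined over $K$,
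$$\theta\cdot D=\sum w_i(D)\ \ (D\text{ at infinity}),\qquad\theta\cdot D\ge\sum w_i(D)\ \ (D\text{ effective}).\tag{4.1}$$
Applying this to the zero and polar divisors of a nonzero polynomial $Q\in K[x,y]$ gives
$$\delta(Q):=-\sum w_i(Q)\ge0.\tag{4.2}$$

By Lemma 2, the $w_i$ are determined by $\theta$. Enlarging $K$ replaces them by multiples of their extensions.

Since $f_*\theta=\mu\theta$, we have $\sum f_*w_i=\sum\mu w_i$ on divisors at infinity. By Lemma 2 again, $\mu^{-1}f_*$ permutes the $w_i$. After passing to an iterate, $f_*w_i=\mu w_i$ for all $i$.

**Claim.** *The only valuation $u$ on $K(x,y)$ with $f_*u=\mu w_i$ is $w_i$.*

Such a $u$ is at infinity, and it suffices to show that it is proportional to some $w_j$. Suppose not. Lemma 2 gives an effective $D$ at infinity with $u(D)>0$ and $\theta\cdot D=0$.

By flattening, $f$ is represented over $K$ by a finite morphism $\phi:Y\to X'$, where $X'$ is a model and $Y$ is a normal surface dominating a model that carries $D$. The effective divisor $D'=\phi_*D$ has class $f_*D$, and $f^*D'\ge D$. Then
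$$0=\lambda\,\theta\cdot D=\theta\cdot D'\ge w_i(D')=\mu^{-1}u(f^*D')>0.$$
This contradiction proves the claim.

The extension $K(x,y)/f^*K(x,y)$ has degree $\lambda_2$. Valuations of residue characteristic zero have no defect. So the claim shows that $\lambda_2$ is the product of the ramification index and the residue degree at $w_i$.

If $w_i$ is not divisorial, its residue field is algebraic over $K$, so the $K$-embedding of this field into itself induced by $f^*$ is onto. Writing $\Gamma_i$ for the value group, we then have $\lambda_2=[\Gamma_i:\mu\Gamma_i]$. There are three types.

* **Type I: $w_i$ is divisorial.** Then $\Gamma_i\cong\mathbf Z$, so $\mu\in\mathbf Z$.
* **Type II: $w_i$ is irrational.** Then $\Gamma_i\cong\mathbf Z^2$. If $\mu$ were rational, we would get $\lambda_2=\mu^2$, that is, $\mu=\lambda$. So $\mu$ is an irrational quadratic integer of norm $\pm\lambda_2$, and its conjugate is $\pm\lambda$.
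* **Type III: $w_i$ is non-divisorial of rational rank one.** Then $\mu=a/b$ in lowest terms. So $\lambda$ is rational, hence an integer, and $a$ divides $\lambda_2$. But $\lambda_2\le[\Gamma_i:a\Gamma_i]\le a$. Thus $a=\lambda_2$ and $b=\lambda>1$, and (E1) holds.

The value of $\mu$ distinguishes the types, so all the $w_i$ have the same type.

### 4.2. Passing to $k$

*Each $w_i$ has only finitely many extensions to $F$.* This is clear in types I and II.

In type III, let $u\in V$ be a normalized extension of $w_i$. Its value group is $\lambda$-divisible, so $u$ is infinitely singular. Choose $K$-linear coordinates with $u(x)=-1$. Then $u(Q)=\operatorname{ord}Q(x,\hat y)$, where $\operatorname{ord}(1/x)=1$ and $\hat y=\sum a_jx^{-\beta_j}$. Here the $\beta_j$ are increasing rationals with unbounded denominators [FJ2, §1.2].

Let $\gamma$ be a long finite truncation of $\hat y$. Write its degree over $K((1/x))$ as $N=ee'$, where $e$ is the ramification index and $e'$ the residue degree. A Puiseux series beginning with $\gamma$ has at least $N$ conjugates. So if $0\ne Q\in K[x,y]$ has $\deg_yQ<N$, no root of $Q$ begins with $\gamma$. Factoring $Q$ in $y$ then gives
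$$u(Q)=\operatorname{ord}Q(x,\gamma)\in e^{-1}\mathbf Z.$$
The polynomial $f^{n*}x$ has degree at most $C\lambda^n$, and its value $-\mu^n$ has denominator $\lambda^n$. Take $n$ maximal with $C\lambda^n<N$. Then $\lambda^n$ divides $e$, so $e'\le C\lambda$.

The displayed equality applies to any fixed polynomial once $\gamma$ is long enough. So the minimal polynomial of any element of the residue field of $w_i$ has a root in the residue field of $K((1/x))(\gamma)$, for long $\gamma$. Its degree is therefore at most $C\lambda$. Hence the residue field of $w_i$ is finite over $K$. Its degree is the number of extensions of $w_i$ to $F$, which proves the assertion.

In all three types, enlarge $K$ so that the extensions are unique. Then $w_i=c_iv_i$, where $c_i>0$ and $v_i\in V$ is Galois invariant. By Galois averaging, (4.2) and the equality in (4.1) hold over $k$.

Put $\Theta(v)=\sum_ic_i\alpha(v\wedge v_i)$. For divisorial $v$ we have
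$$\Theta(v)=\theta\cdot Z_v=\lim\lambda^{-n}d(f^n,v)\ge0.\tag{4.3}$$
It follows that $\alpha(v_i)>-\infty$. We conclude that
$$\theta=\sum c_iZ_{v_i},\qquad f_*v_i=\mu v_i,\qquad\Theta(v_i)=\lim(\mu/\lambda)^n=0.\tag{4.4}$$
The last equation shows that the $v_i$ are pairwise incomparable.

We will use the following observation.

**(∗)** *If $\sum_jc_j\alpha(\,\cdot\wedge v_j)$, with all $c_j>0$, vanishes at every $v_i$, then it is nonnegative on $V$. It vanishes at $v$ only if $v\ge v_i$ for some $i$.*

Indeed, choose $i$ with $v\wedge v_i$ maximal. Then $v\wedge v_j\le v_i\wedge v_j$ for all $j$. The inequality is strict for $j=i$ unless $v\ge v_i$.

### 4.3. Type I is impossible

Here $\theta$ is a real divisor on an admissible model $X$, and $\lambda\in\mathbf Z$. The equation $f^*D=\lambda D$ is defined over $\mathbf Q$, and by (C3) its solutions are the multiples of $\theta$. So some positive multiple $D$ of $\theta$ is an integral divisor at infinity.

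The divisor $D$ is nef, has $D^2=0$, and is effective by (4.3). Hence it has degree zero on each of its components. Since $D_{\rm red}$ is a forest of rational curves, $\mathcal O(D)$ is trivial on $D_{\rm red}$.

Choose $n$ such that $\lambda^n$ exceeds all coefficients of $D$. Resolve $f^n$ to a morphism $\phi:X'\to X$, where $X'$ is admissible and dominates $X$. Let $D'$ be $D$ viewed on $X'$. Then $\phi^*D=\lambda^nD'$, so $\phi^*D_{\rm red}\ge D'$. Thus $\phi$ maps the scheme $D'$ into $D_{\rm red}$, and $\mathcal O(\lambda^nD')$ is trivial on $D'$.

The group $\operatorname{Pic}(D')$ is torsion-free. Indeed, $\operatorname{Pic}(D'_{\rm red})$ is free. The kernel of restriction to $D'_{\rm red}$ is $H^1(1+\mathcal N)\cong H^1(\mathcal N)$, where $\mathcal N$ is the nilradical, and this is a $\mathbf Q$-vector space. So $\mathcal O(D')$ is trivial on $D'$.

Since $H^1(X',\mathcal O)=0$, a trivializing section lifts to $X'$. This gives a non-constant polynomial $Q$ with $D_Q=D'$. Therefore
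$$h(Q(P_{n+1}))=\lambda h(Q(P_n))+O(1).$$
As $h(Q(P_n))\to\infty$, we get $h_n\gtrsim\lambda^n$. This contradicts slowness.

### 4.4. Type II is impossible

Here $\mu>1$. Also $r\ge2$, since $r=1$ would give $\alpha(v_1)=0$, whereas $\alpha(v_1)$ is irrational.

*First we show that $\sum c_iA(v_i)\ge0$.* Suppose not. Choose rationals $c_i'$ close to $c_i$. On a segment with $v_i$ in its interior, choose $v_i'$ close to $v_i$ with
$$c_i'\alpha(v_i')=-\sum_{j\ne i}c_j'\alpha(v_i\wedge v_j).$$
The right side is rational, so $v_i'$ is divisorial. For $i\ne j$ we have $v_i'\wedge v_j'=v_i\wedge v_j$.

Realize the $v_i'$ by boundary curves $E_i$ of an admissible $X$, and put $\theta'=\sum c_i'Z_{v_i'}$. By (∗), $\theta'$ is effective. It meets the $E_i$ positively and has degree zero on the other boundary curves. So $\theta'$ is nef, and $\theta'^2=0$. Moreover,
$$(K_X+\Delta_X)\cdot\theta'=\sum c_i'A(v_i')<0.$$
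Number the $E_i$ so that $\theta'\cdot E_1$ is minimal. Since $r\ge2$, we get $-K_X\cdot\theta'>2\theta'\cdot E_1$. For large divisible $N$, Riemann–Roch gives
$$\chi(N\theta'-E_1)=\tfrac N2(-K_X\cdot\theta'-2\theta'\cdot E_1)+O(1)>0,$$
and $h^2$ vanishes by duality. So $N\theta'-E_1$ is an effective class. But it meets the nef class $\theta'$ negatively, a contradiction.

*Next we study the Jacobian along the orbit.* By (V4), $v_i(J)=(\mu-1)A(v_i)$. This is nonzero because $A(v_i)$ is irrational, so $J$ is non-constant. The inequality just proved gives $\delta(J)\le0$. By (4.2), $\delta(J)=0$, and then $\delta(f^{n*}J)=0$ for all $n$.

Write $\mu^2=p\mu+q$ with $p,q\in\mathbf Z$. Then
$$f^{2*}J\big/\big((f^*J)^pJ^q\big)=Q/Q',$$
where $Q,Q'$ are polynomials with $\delta(Q)=\delta(Q')=0$ and $v_i(Q)=v_i(Q')$ for all $i$. The residue field of $v_1$ is $k$, so $v_1(Q-cQ')>v_1(Q)$ for some $c\in k^*$. This contradicts (4.2) unless $Q=cQ'$.

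Hence $\xi_n=J(P_{n+1})/J(P_n)$ satisfies $\xi_{n+2}=\xi_{n+1}^p\xi_n^q$ for large $n$. The $\xi_n$ lie in a finitely generated subgroup of $K^*$. By Dirichlet's unit theorem, the vectors $(\log|\xi_n|_{\mathfrak p})_{\mathfrak p}$ lie in a discrete lattice.

Each lattice coordinate is an integer sequence $a\mu^n+a'(\pm\lambda)^n$, with $a'$ conjugate to $a$. Since $h(\xi_n)\lesssim h_n=o(\lambda^n)$, we have $a'=0$, and so $a=0$. Thus $\xi_n$ is a root of unity for large $n$, and $h(J(P_n))$ is bounded. This is impossible because $J$ is non-constant.

### 4.5. Type III

We already have (E1). The $v_i$ are infinitely singular, so they are ends of $V$. The function $\Theta$ is continuous, and by (∗) it vanishes exactly at the $v_i$. Put $c_0=\max\Theta$. Extend $\Theta$ homogeneously, and by zero on valuations not at infinity. Then, for all $v\in V$,
$$\Theta(f_*v)=\lambda\Theta(v),\qquad \Theta(v)/c_0\le\lambda^{-j}d(f^j,v)\le\Theta(v)+\varepsilon_j,\qquad\varepsilon_j\to0.\tag{4.5}$$

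The identity follows from (4.3) by continuity, and it implies the lower bound. For the upper bound, $d(f^j,\cdot)$ is decreasing, and $\Theta$ factors through the retraction onto $\bigcup_i[-\deg,v_i]$. So it suffices to work on these segments. There the convergence in (4.3) is uniform, because the functions are monotone and the limit is continuous.

By (4.5), the slow valuations are exactly the $v_i$. So (E2) holds.

**The canonical class.** Suppose $A(v_i)<\infty$. For $v<v_i$ close to $v_i$, (V1) gives $d(f,v)=\mu$ and $v(J)=v_i(J)$. Thus $f_\bullet v\le v_i$, and (V4) gives
$$\mu\big(A(v_i)-A(f_\bullet v)\big)=A(v_i)-A(v).$$
So $f_\bullet v\in[v,v_i]$. Iterating, we get $d(f^n,v)=\mu^n$, although $v$ is not slow. Hence $A(v_i)=\infty$ for every $i$. By (V4) and (4.4), $\theta\cdot(K_X+\Delta_X)>0$ for some $X$.

**Finite places.** Suppose the orbit is unbounded at a finite place, with local height $\tau$. Every sequence of points with $\tau\to\infty$ has a subsequence converging to some $v\in V$, in the sense that $-\log|Q|/\tau\to v(Q)$ for all polynomials $Q$. Along it, $(\tau\circ f^j)/\tau\to d(f^j,v)$.

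Fix $j$ with $\varepsilon_j<1/(4c_0)$ and $\lambda^j/(2c_0)>\mu^j$. Call a point *trapped* if $\tau\circ f^j\ge\lambda^j\tau/(2c_0)$ at that point. By (4.5):

* a limit $v$ of trapped points has $\Theta(f^j_\bullet v)\ge1-2c_0\varepsilon_j>1/2$;
* points converging to a $v$ with $\Theta(v)>1/2$ are eventually trapped.

So $f^j$ preserves the set of trapped points with $\tau$ sufficiently large. A slow orbit cannot meet this set.

If $\Theta(v)>0$, then (4.5) gives $\Theta(f^n_\bullet v)>1/2$ for large $n$. Hence every limit of the orbit is one of the $v_i$. As $d(f,v_i)=\mu>1$, it follows that $\tau(P_n)\to\infty$.

Choose coordinates with $v_i(x)=-1$ for all $i$, and put $\varphi=(f^*x)^\lambda/x^{\lambda_2}$. Then $v_i(\varphi)=0$. The residue field of $v_i$ is $k$, so $v_i(f^*\varphi/\varphi-1)>0$ for all $i$. Thus $\varphi(P_{n+1})/\varphi(P_n)\to1$. Since the place is non-archimedean, $|\varphi(P_n)|$ is eventually constant.

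So $b_n=\log|x(P_{n+1})/x(P_n)|$ satisfies $b_{n+1}=\mu b_n$ for large $n$. These numbers are nonzero and lie in a fixed cyclic group. This is impossible because $\mu\notin\mathbf Z$. Proposition 4 is proved. ∎

## 5. Fast orbits

**Proposition 5.** *If the orbit is fast, then $h_n\asymp\lambda^n$.*

### 5.1. Reduction to a summable error

The valuation $v_*$ is Galois invariant, since $\theta_*$ is. By (3.1) and Lemma 2, every limit valuation $w_{\mathfrak p}$ at infinity is a multiple of $v_*$. So for fixed $c>0$ and $\varphi\in F^*$,
$$-\frac{\log|\varphi(P_n)|_{\mathfrak p}}{\tau_{\mathfrak p}(P_n)}\to v_*(\varphi)\quad\text{as $n\to\infty$ with }\tau_{\mathfrak p}(P_n)\ge ch_n.\tag{5.1}$$

Fix $\mathfrak p\in S$ such that $\tau_n:=\tau_{\mathfrak p}(P_n)\ge h_n/\#S$ for infinitely many $n$. Let $n_0$ be a large such index. We prove by induction that
$$\tau_n\ge\tfrac12\lambda^{n-n_0}\tau_{n_0}\qquad(n\ge n_0).$$
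Together with Lemma 1, this gives the proposition.

Assume the inequality for $n_0\le n<N$, and put $W=\{n_0,\dots,N\}$. By Lemma 1,
$$\tau_n\asymp h_n\asymp\lambda^{n-n_0}\tau_{n_0}$$
for $n_0\le n<N$. The same holds for $n=N$, by (5.1) applied at $N-1$. Thus (5.1) applies throughout $W$.

*In the rest of §5, constants are independent of $n_0$ and $N$, and $o(1)$ refers to $n_0\to\infty$, uniformly in $N$.*

It suffices to find a fixed $\psi\in F^*\otimes\mathbf R$ with $v_*(\psi)<0$, such that $T_n=\log|\psi(P_n)|_{\mathfrak p}$ satisfies
$$\sum_{n_0\le n<N}\Big|\frac{T_{n+1}}{\lambda T_n}-1\Big|=o(1).\tag{5.2}$$
Indeed, $T_n/\tau_n=-v_*(\psi)+o(1)$ on $W$. So (5.2) gives $\tau_N=(1+o(1))\lambda^{N-n_0}\tau_{n_0}$, which closes the induction.

**Suppose $v_*$ is not divisorial.** Its residue field is $k$. Let $U=\{\varphi\in F^*:v_*(\varphi)=0\}$. Each $\varphi\in U$ has $v_*(\varphi-c)>0$ for some $c\in k^*$, so $\log|\varphi(P_n)|_{\mathfrak p}=O(1)$ on $W$ by (5.1).

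By (V5), $\lambda$ is a simple eigenvalue of $f^*$ on $(F^*/U)\otimes\mathbf R$, and $v_*$ is the corresponding left eigenvector. So there is $\psi$ with $v_*(\psi)=-1$ and $f^*\psi/\psi^\lambda\in U\otimes\mathbf R$. Then $T_{n+1}=\lambda T_n+O(1)$, and (5.2) follows.

### 5.2. The divisorial case

A blowup chart gives $F=k(t,z)$ with $v_*$ a positive multiple of $\operatorname{ord}_t$. Modulo $t$, we have
$$f^*t/t^\lambda\equiv a(z),\qquad f^*z\equiv g(z),$$
where $a\ne0$ and $g$ are rational functions and $m=\deg g\ge1$. The ramification index of $f$ at $v_*$ is $\lambda$, and the residue degree is $m$. Hence $\lambda m\le\lambda_2$, so $m<\lambda$.

We may assume from the start that $t$, $z$, and the zeros and poles of $a$ are defined over $K$. Take $\psi=1/t$, and write $t_n,z_n$ for the values of $t,z$ at $P_n$. Let $\operatorname{dist}$ be the chordal distance at $\mathfrak p$. For $\beta\in\mathbf P^1(k)$, put $r_\beta(n)=-\log\operatorname{dist}(z_n,\beta)\ge0$.

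By (5.1), $r_\beta(n)=o(T_n)$ on $W$ for each fixed $\beta$. Also by (5.1),
$$T_{n+1}=\lambda T_n-\log|a(z_n)|_{\mathfrak p}+O(1),\qquad\operatorname{dist}(z_{n+1},g(z_n))\le e^{-T_n/2}.\tag{5.3}$$
In particular, $T_{n+1}=(\lambda+o(1))T_n$. To obtain (5.2), it suffices to prove that for each fixed $b\in\mathbf P^1(k)$,
$$\sum_{n\in W}r_b(n)/T_n=o(1).\tag{5.4}$$

We use two standard facts. The map $g$ is Lipschitz for $\operatorname{dist}$. Also, counting preimages with multiplicity, and uniformly in $z$ and $\beta$,
$$\log\operatorname{dist}(g(z),\beta)=\sum_{g(\beta')=\beta}\log\operatorname{dist}(z,\beta')+O(1).\tag{5.5}$$

**Step 1: reduction to non-periodic $b$.** Suppose $b$ lies in a cycle $\mathcal C$ of $g$. The points of $\mathcal C'=g^{-1}(\mathcal C)\setminus\mathcal C$ are not periodic. Put $\rho_n=\max_{\beta\in\mathcal C}r_\beta(n)/T_n$, and fix $\kappa\in(m/\lambda,1)$. By (5.3) and (5.5), for $n_0\le n<N$,
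$$\rho_{n+1}\le\kappa\rho_n+\sum_{\beta\in\mathcal C'}r_\beta(n)/T_n+O(1/T_n).$$
Summing over $n$ reduces (5.4) to the points of $\mathcal C'$.

So assume that $b$ is not periodic. The sets $B_j=g^{-j}(b)$ are then pairwise disjoint. The multiplicity of $g^j$ at a point of $B_j$ is bounded independently of $j$, because its orbit meets each critical point at most once before reaching $b$.

Below, $C^j$ denotes an exponential bound whose base may increase from line to line. Points of $B_j$ have degree and height at most $C^j$. By Liouville's inequality, distinct points of $B_j$ are at distance at least $\exp(-C^j)$. Likewise, a nonzero value of a fixed polynomial at a finite point of $B_j$ has absolute value between $\exp(-C^j)$ and $\exp(C^j)$.

**Step 2: reduction to counting.** Put
$$I_j=\{n\in W:\ n-j\ge n_0,\ r_b(n)\ge T_{n-j}\}.$$
We will prove that
$$\#I_j\lesssim j^3m^j\quad\text{for all large }j.\tag{5.6}$$

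This implies (5.4), as follows. If $n$ lies in no $I_j$, then $r_b(n)<T_{n_0}$. So $r_b(n)/T_n$ is both $o(1)$ and $O(\lambda^{n_0-n})$, and these terms sum to $o(1)$.

Otherwise, let $j$ be least with $n\in I_j$. Since $r_b(n)=o(T_n)$, this $j$ tends to infinity with $n_0$. By minimality, $r_b(n)/T_n\lesssim\lambda^{-j}$. These terms are therefore bounded by a tail of the convergent series $\sum j^3(m/\lambda)^j$.

**Step 3: going backwards.** *There is $c_1\in(0,1/2)$ with the following property. If $n\in I_j$ and $T_{n-j}\ge C^j$, then $r_\beta(n-j)\ge c_1T_{n-j}$ for some $\beta\in B_j$.*

By (5.3) and the Lipschitz property, $\operatorname{dist}(g^j(z_{n-j}),b)\le C^j\exp(-T_{n-j}/2)$. By (5.5), the sum of the $r_\beta(n-j)$ over $\beta\in B_j$, with multiplicities, is at least $T_{n-j}/2-C^j$. The points of $B_j$ are separated, so all but the nearest one contribute at most $C^j$ in total. The multiplicities are bounded, and the assertion follows.

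**Step 4: auxiliary polynomials.** Choose $C_0\ge1$ with $h([1:t_n:z_n])\le C_0T_n$ on $W$. Fix an integer $D\ge1$ such that $M=(D+1)(D+2)/2$ satisfies $M-1\ge4C_0D$. Then fix $s$ such that $c_1T_{l+s}\ge(M+1)T_l$ whenever $l,l+s\in W$.

Let $\zeta$ be an indeterminate, and put $\sigma=f^{s*}z-g^s(\zeta)$. Then $t,\sigma$ are local parameters at the point $(t,z)=(0,\zeta)$ over $K(\zeta)$. The ideal $(t^i,\sigma)$ has colength $i$. So the polynomials of degree at most $D$ in $t,z$ over $K(\zeta)$ have a basis $L_0,\dots,L_{M-1}\in K[\zeta][t,z]$ such that
$$L_i=a_it^i+b_i\sigma,$$
with $a_i,b_i$ regular at $(0,\zeta)$.

For large $j$, the sets $B_j$ and $B_{j+s}$ avoid any given finite set. So the specializations $\zeta=\beta\in B_{j+s}$ keep the $L_i$ independent, and keep the denominators of $a_i,b_i$ nonzero at $(0,\beta)$.

Let $n\in I_j$, and put $l=n-j-s$. After discarding $O(j)$ values of $n$, we may assume that $l\ge n_0$ and that $T_l$ exceeds any prescribed bound $C^j$. Then $n\in I_{j+s}$ as well. Step 3 gives $\beta\in B_{j+s}$ and $\beta'\in B_j$ with
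$$r_\beta(l)\ge c_1T_l,\qquad r_{\beta'}(l+s)\ge c_1T_{l+s}.$$
Both $g^s(\beta)$ and $\beta'$ lie within $O(e^{-c_1T_l})$ of $z_{l+s}$. By separation, they are equal.

So at $(t_l,z_l;\beta)$ we have $|\sigma|_{\mathfrak p}=|z_{l+s}-\beta'|_{\mathfrak p}\le e^{-MT_l}$. The point $(t_l,z_l)$ is within $\exp(-c_1T_l+C^j)$ of $(0,\beta)$. By the Liouville bounds of Step 1, $a_i$ and $b_i$ have absolute value at most $\exp(C^j)$ there. Hence
$$\log|L_i(t_l,z_l;\beta)|_{\mathfrak p}\le-iT_l+C^j.\tag{5.7}$$

**Step 5: proof of (5.6) when $m=1$.** Here $b$ is $K$-rational, since the sets $\mathcal C'$ in Step 1 are empty. So $\beta=g^{l-n}(b)\in K$. The number $L_{M-1}(t_l,z_l;\beta)\in K$ has height at most $C_0DT_l+C^j$. By (5.7) and the product formula, it is zero.

Thus $(P_l,g^{l-n}(b))$ lies on a fixed proper closed subset $Y\subset\mathbf A^2\times\mathbf P^1$, defined by $L_{M-1}$. By Noetherianity, there is $i_0$ with
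$$\bigcap_{0\le i\le i_0}(f\times g)^{-i}Y=\bigcap_{i\ge0}(f\times g)^{-i}Y.$$
After discarding $O(j)$ more values of $n$, the argument above also applies with $j+1,\dots,j+i_0$ in place of $j$. It follows that $(P_i,g^{i-n}(b))\in Y$ for all large $i$.

For large $i$, the fiber of $Y$ over $P_i$ has bounded cardinality, because every curve contains only finitely many $P_i$. The points $g^{i-n}(b)$ are distinct for distinct $n$. So only boundedly many $n$ remain, and $\#I_j=O(j)$.

**Step 6: proof of (5.6) when $m\ge2$.** We use the following case of Evertse's quantitative Subspace Theorem [Ev], obtained by taking the coordinate forms at all places other than $\mathfrak p$. Heights and norms in it are Euclidean at archimedean places, which changes our estimates only by $O(1)$.

> Let $\Lambda_1,\dots,\Lambda_M$ be independent linear forms in $M$ variables, of height at most $h_0$, with coefficients in an extension of $K$ of degree at most $d_0$. The nonzero $\mathbf x\in K^M$ with $h(\mathbf x)\ge h_0$ and
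> $$\sum_i\log\frac{|\Lambda_i(\mathbf x)|_{\mathfrak p}}{\|\mathbf x\|_{\mathfrak p}}<\log|\det(\Lambda_i)|_{\mathfrak p}-(M+1)h(\mathbf x)$$
> lie in $O(\log^2(4d_0))$ proper subspaces. The constant depends only on $M$ and $\#S$.

Fix $\beta\in B_{j+s}$, and consider the indices $l$ attached to it in Step 4. Let $\mathbf x$ be the vector of monomials of degree at most $D$ in $t_l,z_l$. Then $\|\mathbf x\|_{\mathfrak p}\ge1$ and $T_l\le h(\mathbf x)\le C_0DT_l+O(1)$.

View the $L_i(\,\cdot\,;\beta)$ as linear forms in $\mathbf x$. Their heights, their field degrees, and the absolute value of $\log|\det|_{\mathfrak p}$ are at most $C^j$. Our choice of $D$ gives $M(M-1)/2\ge(M+1)C_0D+1$. So (5.7) implies the inequality in the theorem. Hence the points $(t_l,z_l)$ attached to $\beta$ lie on $O(j^2)$ irreducible curves of degree at most $D$.

Consider one such curve that contains more than $D^2$ of these points. By Bézout's theorem, its equation $Q$ is determined by the first $D^2+1$ of them. Let $l_1$ be the last of these indices. After normalizing one coefficient to $1$, $Q$ is defined over $K$ and has height $O(T_{l_1})$.

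Suppose the curve contains a further point with $T_l\ge C^jT_{l_1}$. Since $Q(t_l,z_l)=0$, we have
$$\log|Q(0,\beta)|_{\mathfrak p}\le-c_1T_l+C^j+O(T_{l_1}).$$
Liouville's inequality then forces $Q(0,\beta)=0$. The curve is not $\{t=0\}$, so $[K(\beta):K]\le D$. But $\bigcup_jB_j$ has bounded height, because $m\ge2$. By Northcott's theorem, this cannot happen for large $j$.

So each curve contains $O(j)$ of our points. As $\#B_{j+s}\le m^{j+s}$, we obtain (5.6). Proposition 5 is proved. ∎

## 6. The case $\lambda_2=\lambda_1^2$

**Proposition 6.** *If $\lambda_2=\lambda^2$, then $h_n\asymp\deg f^n$.*

*Proof.* Lemma 1 gives the upper bound. The statement is invariant under polynomial conjugation. By [FJ2, Theorem C], there are two cases.

*Case 1: $\deg f^n\asymp\lambda^n$, and $f$ extends to a morphism of a projective compactification with quotient singularities.*

Let $L$ be ample. The nef classes $\lambda^{-n}f^{n*}L$ are bounded and have self-intersection $L^2$. By the Hodge index theorem, a limit point $L'$ of their Cesàro averages is nef and big. It satisfies $f^*L'=\lambda L'$, and this holds up to $\mathbf R$-linear equivalence because the surface is rational.

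Hence $h_{L'}(P_{n+1})=\lambda h_{L'}(P_n)+O(1)$. Bigness gives $h_{L'}(P_n)\asymp h_n\to\infty$. So $h_n\asymp\lambda^n$.

*Case 2: $\deg f^n\asymp n\lambda^n$, and $f=(p(x),\,a(x)y^\lambda+\text{lower powers of }y)$, with $\deg p=\lambda$ and $\deg a\ge1$.*

Write $P_n=(x_n,y_n)$. Since $h(x_n)\to\infty$, we have $h(x_n)\asymp\lambda^n$. At a place where $x_n$ is bounded, $\tau(P_n)=O(\lambda^n)$.

At any other place, $\log|x_n|\asymp\lambda^n$. Fix a large constant $C$. If $\log|y_n|\ge C\log|x_n|$ for some large $n$, the leading term dominates, and
$$\log|y_{n+1}|\ge\lambda\log|y_n|+\tfrac12\log|x_n|.$$
The condition then persists, and we get $h_n\gtrsim n\lambda^n$, as required.

If this happens at no place, then $h_n\asymp\lambda^n$. A limit class $Z$ then satisfies $Z\cdot D_x>0$ and $Z\cdot f^{j*}H\lesssim\lambda^j$. We have $f^*D_x=\lambda D_x$, so $f_*D_x=\lambda D_x$ by (C2). The nef class $N=Z+D_x$ therefore has $N^2>0$ and $N\cdot f^{j*}H\lesssim\lambda^j$. By (C1), $\deg f^j=H\cdot f^{j*}H\lesssim\lambda^j$, a contradiction. ∎

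## 7. Proofs of the theorems

**Proof of Theorem A.** By Propositions 3, 5 and 6, (1.1) holds unless $\mu<\lambda$ and the orbit is slow. In that case, Propositions 3 and 4 show that $f$ is exceptional and give assertions 1 and 2.

They also give an admissible $X$ such that $h_{K_X+\Delta_X}(P_n)/h_n$ tends to a positive limit. Vojta's conjecture [Vo] predicts that, for every $\varepsilon>0$, the $S$-integral points of $X\setminus\Delta_X$ outside some curve satisfy $h_{K_X+\Delta_X}\le\varepsilon h+O(1)$. The orbit violates this, which is assertion 3. ∎

**Proof of Theorem B.** Lemma 1 gives $\hat h<\infty$. Suppose $\mu<\lambda$ and $\hat h(P)=0$.

If the orbit is dense, it is slow by Propositions 3 and 5, so $\alpha_f(P)=\mu<\lambda$. If the orbit is finite, then $\alpha_f(P)=1$.

Otherwise, some iterate $f^p$ preserves an irreducible curve that contains a point $P'$ of the orbit. The induced map on the smooth completion of this curve has an infinite orbit. It also has a nonempty finite backward invariant set, namely the points at infinity. So the completion is $\mathbf P^1$.

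Let $e$ be the degree of the induced map. If $e=1$, then $h(f^{pn}P')=O(n)$ and $\alpha_f(P)=1$. If $e\ge2$, then $h(f^{pn}P')\asymp e^n$ and $\alpha_f(P)=e^{1/p}$. Since $\hat h(P)=0$, we must have $e<\lambda^p$. In every case, $\alpha_f(P)<\lambda$. ∎
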